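\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,mathtools,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb E}
\newcommand{\Pbb}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\rE}{\mathrm E}
\newcommand{\rP}{\mathrm P}
\newcommand{\sH}{\mathsf H}
\newcommand{\sD}{\mathsf D}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sa}{\mathsf a}
\newcommand{\sfb}{\mathsf b}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title[KPZ with scale-invariant noise]{The KPZ Equation with Scale-Invariant Noise in Dimension Three and Higher}
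\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $h_\eps$ solve the KPZ equation on $\R^d$, $d\geq3$, at coupling $\kappa$, with a Gaussian noise that is white in time, has the scaling-critical spatial covariance $|x|^{-2}$, and is mollified at scale $\eps$. Let $\kappa_c\geq(d-2)/2$ be the largest coupling at which the free energy of the associated directed polymer vanishes. We prove that for every fixed $0<\kappa<\kappa_c$, and also for $\kappa=\kappa_c$ if $d=3$, the field $h_\eps$ converges as $\eps\to0$ after subtraction of a constant of order $\log\eps$. The limit is self-similar and non-Gaussian, and does not depend on the mollifier. In the same range, the polymer is diffusive and its quenched law has a random scaling limit.
\end{abstract}
\maketitle

\section{Main results}
Fix $d\geq3$, and let $\xi$ be the centered Gaussian noise on $\R\times\R^d$ with
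\[
\E[\xi(g)^2]=\|g\|^2:=\int_\R\iint\frac{g(s,x)g(s,y)}{|x-y|^2}\,dx\,dy\,ds.
\]
A \emph{mollifier} is a smooth even probability density $\phi$ supported in the unit ball of $\R^d$. Put $\phi_\eps:=\eps^{-d}\phi(\cdot/\eps)$. The spatially mollified noise $\xi_\eps:=\phi_\eps*\xi$ has spatial covariance $R_\eps:=\phi_\eps*\phi_\eps*|\cdot|^{-2}$. For $\kappa>0$ and a bounded measurable function $h_0$, let $h_\eps$ be the Cole--Hopf solution of
\begin{equation}\label{eq:kpz}
\partial_th_\eps=\tfrac12\Delta h_\eps+\tfrac12|\nabla h_\eps|^2+\kappa\xi_\eps-\tfrac12\kappa^2R_\eps(0),\qquad h_\eps(0,\cdot)=h_0.
\end{equation}
The coupling $\kappa$ does not depend on $\eps$.

Let $B$ be a Brownian motion, started at $x$ under $\rP_x$. The polymer weights and the partition function are
\begin{equation}\label{eq:weights}
e^\eps_{r,t}:=\exp\Big(\kappa\int_r^t\xi_\eps(s,B_s)\,ds-\frac{\kappa^2}2R_\eps(0)(t-r)\Big),\qquad Z^\eps_t(x):=\rE_x[e^\eps_{0,t}].
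\end{equation}
Define the centering, the free energy and the critical coupling by
\[
m_\eps:=\E\log Z_1^\eps(0),\qquad
\mathfrak f(\kappa):=\lim_{T\to\infty}\frac{\E\log Z^1_T(0)}T\leq0,\qquad
\kappa_c:=\sup\{\kappa:\mathfrak f(\kappa)=0\}.
\]
The limit exists by superadditivity \cite{RT}. We check in Corollary~\ref{cor:kc} that $\kappa_c$ does not depend on $\phi$ and that $(d-2)/2\leq\kappa_c<\infty$. Our assumption is
\begin{equation}\label{eq:assumption}
0<\kappa<\kappa_c,\qquad\text{or}\qquad d=3\ \text{ and }\ \kappa=\kappa_c.
\end{equation}

\begin{theorem}\label{thm:main}
Assume \eqref{eq:assumption}. For every $t>0$ and bounded measurable $h_0$, there is a random distribution $h(t,\cdot)$, which is a function of $\xi$ and does not depend on $\phi$, such that for all $\sigma>0$ and $\chi\in C_c^\infty(\R^d)$,
\[
\E\Big[\big\|\chi\cdot\big(h_\eps(t,\cdot)-m_\eps-h(t,\cdot)\big)\big\|_{H^{-\sigma}}^2\Big]\xrightarrow[\eps\to0]{}0.
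\]
\end{theorem}

We next describe the limit. We write $h(t,\psi)$ for its action on $\psi\in C_c^\infty(\R^d)$.

\begin{theorem}\label{thm:properties}
Assume \eqref{eq:assumption}.
\begin{enumerate}
\item[(i)] There is $\gamma=\gamma(d,\kappa)>0$ such that $m_\eps=-(2\gamma+o(1))\log(1/\eps)$. If $h_0=0$ and $\lambda>0$, the fields $h(\lambda^2t,\lambda x)$ and $h(t,x)-2\gamma\log\lambda$ have the same law.
\item[(ii)] If $h_0=0$, then $\Var h(1,\phi_\delta)\asymp\log(1/\delta)$ as $\delta\to0$.
\item[(iii)] If $\psi\geq0$ and $\int\psi=1$, then $y^{-2}\log\Pbb(h(t,\psi)\geq y)\to0$ as $y\to\infty$. In particular, $h(t,\psi)$ is not Gaussian.
\item[(iv)] Let $h^T$ be the limit obtained by starting \eqref{eq:kpz} at time $-T$. If $t\in\R$ and $\int\psi=0$, then $h^T(t,\psi)$ converges in $L^2$ as $T\to\infty$ to a variable $h^\infty(t,\psi)$ that does not depend on $h_0$. The law of $h^\infty$ is invariant under translations and under $(t,x)\mapsto(\lambda^2t,\lambda x)$, and $\Var h^\infty(0,\phi_\delta-\phi)\asymp\log(1/\delta)$ as $\delta\to0$.
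\end{enumerate}
\end{theorem}

Our last result is about long polymers in the fixed environment $\xi_1$.

\begin{theorem}\label{thm:polymer}
Assume \eqref{eq:assumption}. As $T\to\infty$,
\[
\E\log Z_T^1(0)=-(\gamma+o(1))\log T,\qquad\Var\log Z^1_T(0)\asymp\log T.
\]
The law of $(T^{-1/2}B_{sT})_{s\in[0,1]}$ under the polymer measure $e^1_{0,T}\,d\rP_0/Z_T^1(0)$ converges in distribution to a random probability measure $\sQ$ on $C([0,1],\R^d)$, and $\sQ$ is not deterministic.
\end{theorem}

Theorem~\ref{thm:main} is false for $\kappa>\kappa_c$, where $\E h_\eps(2,x)-m_\eps\sim\mathfrak f(\kappa)\eps^{-2}$. We do not study time-dependent centerings in that phase. The one case in which we cannot decide whether Theorem~\ref{thm:main} holds is $\kappa=\kappa_c$ with $d\geq4$.

\subsection{Motivation and previous results}
The KPZ equation with a noise covariance decaying like $|x|^{-\vartheta}$ goes back to Medina, Hwa, Kardar and Zhang \cite{MHKZ}. For $\vartheta<d$, a diffusive change of scale by a factor $\lambda$ multiplies the coupling by $\lambda^{1-\vartheta/2}$, so that $\vartheta=2$ separates two regimes. For $2<\vartheta<d$ and small coupling, Gerolla, Hairer and Li \cite{GHL} proved that the large-scale fluctuations are Gaussian and solve an additive stochastic heat equation. For $\vartheta<2$, Lacoin \cite{Lacoin} proved that at every coupling the free energy is negative and the polymer is superdiffusive. He left open the borderline $\vartheta=2$. There the equation is invariant under scaling, and the solution theories for subcritical singular equations do not apply.

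At $\vartheta=2$, Mueller and Tribe \cite{MT} solved the linear equation for $e^h$ when $\kappa<(d-2)/2$, and spatial averages of their solution were studied in \cite{KT}. That solution is a singular measure, so it has no logarithm and does not define $h$. Dunlap, Hairer and Li \cite{DHL} found the one-point statistics of semilinear heat equations with this noise, for a coupling that tends to zero logarithmically. Cao, Rang and Wu \cite{CRW} recently proved that $Z^1_T(0)\to0$ for all $\kappa>0$, and that $0<\kappa_c<\infty$. To our knowledge, convergence of \eqref{eq:kpz} or of the polymer path was not known for any fixed $\kappa>0$.

The closest analogue of Theorem~\ref{thm:main} is the construction of the critical two-dimensional KPZ process \cite{KPZ2D}, a renormalized logarithm of the stochastic heat flow of \cite{CSZ}. In that setting the coupling is tuned to zero, the covariance of the limit diverges like $\log\log$, and a change of scale shifts the parameter. The proof uses moment estimates and the approximation of \cite{GT} by products of independent partition functions. Here the noise has the same strength at all scales, and the argument does not require second moments.

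Our starting point is the swapping argument that Cosco, Nakajima and Zeitouni \cite{CNZ} introduced to study the maximum of the critical two-dimensional polymer. They bound the determinant $Z_t(x)Z_s(y)-Z_s(x)Z_t(y)$ by exchanging two paths inside dyadic time blocks. Every block that is diffusive and free of disorder cancels a fixed fraction of the weight, and terms with few such blocks are negligible. We also use Chen's convexity theorem \cite{Chen} to bound negative moments, an idea of Liu and Xie \cite{LX} that is exploited in both \cite{KPZ2D} and \cite{CNZ}. The comparison with a partition function whose noise is removed near the starting point appears in \cite{KPZ2D}.

\subsection{Notation}
We usually omit $\eps$ from the notation. Let $p_t$ be the heat kernel. For $0\leq r\leq t$, $s<t$ and a bounded path functional $F\geq0$, set
\[
Z_{r,t}(x;F):=\rE_x[e_{r,t}F(B)],\qquad
\cZ_{s,t}(x,y):=p_{t-s}(y-x)\,\rE[e_{s,t}\mid B_s=x,\,B_t=y].
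\]
In $Z_{r,t}(x;F)$ the path starts at time $0$, but feels the noise only during $[r,t]$. We drop $r$ when $r=0$, and $F$ when $F=1$. We write $\sQ_t^\eps(F):=Z_t(0;F)/Z_t(0)$ for the polymer measure.

The noise $\lambda^2\xi(\lambda^2s,\lambda x)$ has the law of $\xi$, and
\begin{equation}\label{eq:scaling}
\lambda^2R_\eps(\lambda x)=R_{\eps/\lambda}(x).
\end{equation}
Hence dividing times by $\lambda^2$ and distances by $\lambda$ only replaces $\eps$ by $\eps/\lambda$. We refer to this as \emph{scaling}. Finally, for fixed $t$, after the replacement of $\xi(s,\cdot)$ by $\xi(t-s,\cdot)$, which is the same for all $\eps$ and $\phi$, the Feynman--Kac formula reads
\begin{equation}\label{eq:FK}
h_\eps(t,x)=\log Z_t\big(x;e^{h_0(B_t)}\big).
\end{equation}

\subsection{Structure of the paper}
We write $\log Z_1(x)$ as the sum over $j$ of the terms $\log(Z_{4^{-j}}(x)/Z_{4^{-j-1}}(x))$. The $j$th term decorrelates beyond distance $2^{-j}$, so its fluctuations are small as a distribution. It then suffices to show that each ratio converges, although its numerator and denominator both tend to zero. This follows from Proposition~\ref{prop:swap}: erasing the noise on $[0,r]$ changes the logarithm of a ratio by $O(r^\alpha)$, uniformly in $\eps$. The reduction is carried out in Section~\ref{sec:main}.

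Proposition~\ref{prop:swap} is proved by swapping in Section~\ref{sec:swap}. In \cite{CNZ}, the blocks without disorder come from a chaos expansion, in which a typical block contributes little. There is no such small parameter here. We show instead that the disordered kernel of a block dominates a \emph{random kernel of rank one}, which is comparable to it for most pairs of endpoints (Lemma~\ref{lem:rankone}). Swapping cancels this rank-one part exactly.

The construction of the rank-one kernel needs a bound on the entropy lost by erasing the noise in the middle of a bridge (Proposition~\ref{prop:erasure}). We derive it in Section~\ref{sec:prelim} from the vanishing of the free energy, using the fact that the model is stationary in logarithmic time. Theorems~\ref{thm:properties} and~\ref{thm:polymer} are proved in Section~\ref{sec:properties}. Appendix~\ref{app:bridge} contains a fractional moment estimate, and Appendix~\ref{app:critical} treats $\kappa=\kappa_c$ in dimension three.

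\subsection{Conventions}
Positive constants $c,C$ may depend on $d$, $\kappa$, the mollifiers and the parameters fixed in a statement, but never on $\eps$. Their values may vary between occurrences. We write $\|\cdot\|_p$ for the norm of $L^p(\Pbb)$. Laws of fields are understood as finite-dimensional distributions. Relations between kernels are understood for almost every pair of endpoints.

\section{Preliminaries}\label{sec:prelim}

\subsection{Entropy of partition functions}
Let $\rP$ be a law on paths. A \emph{covariance} is a function $K(B,B')=\langle\Phi(B),\Phi(B')\rangle$, where $\Phi$ is a bounded measurable map into a separable Hilbert space. We order covariances by declaring $K\preceq K+K'$. If $G$ is a centered Gaussian field with covariance $K$, put
\[
Z[K]:=\rE\big[e^{G(B)-K(B,B)/2}\big],\quad\sH(K):=\E\big[Z[K]\log Z[K]\big],\quad\sD(K\,|\,K'):=\sH(K+K')-\sH(K').
\]

\begin{lemma}\label{lem:entropy}
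\begin{enumerate}
\item[(a)] $\E\log Z[K]$ is nonincreasing in $K$, and $\sD(K\,|\,K')$ is nondecreasing in each argument. In particular, $\sH(K+K')\geq\sH(K)+\sH(K')$.
\item[(b)] $\sH(K)$ and $\E\log Z[K]$ are $\frac12$-Lipschitz in $K$ for the supremum norm. Moreover, $\sH(K)\geq\frac12\rE^{\otimes2}[K]$.
\item[(c)] $\E\log Z[K]\geq-\sH(K)$ and $\E[Z[K]^{-1}]\leq e^{2\sH(K)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take independent fields with covariances $K_1,K_2,K_3$, and let $Z_1,Z_{12},\dots$ be the partition functions of the indicated sums. Since $Z_1$ is a conditional expectation of $Z_{12}$, Jensen's inequality gives the first claim and the monotonicity of $\sD$ in its first argument. Given the first field, $Z_{12}$ and $Z_{13}$ are independent with mean $Z_1$. So $Z_{12}Z_{13}/Z_1$ is a probability density, and
\[
\sD(K_2\,|\,K_1+K_3)-\sD(K_2\,|\,K_1)=\E\Big[Z_{123}\log\frac{Z_{123}}{Z_{12}Z_{13}/Z_1}\Big]\geq0.
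\]

(b) Let $Z_u:=Z[uK+(1-u)K']$, with Gibbs measure $Q_u$. Gaussian interpolation \cite{Kahane} gives
\[
\frac d{du}\E\varphi(Z_u)=\frac12\E\big[\varphi''(Z_u)Z_u^2\,Q_u^{\otimes2}(K-K')\big].
\]
The Lipschitz bounds follow with $\varphi(z)=z\log z$ and $\varphi(z)=\log z$. For the former choice and $K'=0$, the right side is $\frac12\E[Z_u|Q_u(\Phi)|^2]$. By Jensen's inequality this is at least $\frac12|\rE\Phi|^2=\frac12\rE^{\otimes2}[K]$.

(c) By projecting $\Phi$ and passing to the limit, we may assume that its range is finite dimensional. Then $\log Z[K]$ is a convex Lipschitz function of a standard Gaussian vector. For any such function, \cite[Theorem~1]{Chen} states that $\Psi(u):=u^{-1}\log\E e^{u\log Z[K]}$, with $\Psi(0):=\E\log Z[K]$, is convex on $\R$. Since $\Psi(1)=0$ and $\Psi'(1)=\sH(K)$, we get $\Psi(0)\geq-\sH(K)$ and $\Psi(-1)\geq-2\sH(K)$.
\end{proof}

\subsection{Logarithmic time}
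Let $O$ be the stationary Ornstein--Uhlenbeck process in $\R^d$ whose independent coordinates have covariance $e^{-|\tau-\tau'|/2}$. A \emph{scale function} is a measurable $a:\R\to(0,\infty)$ such that $a$ and $1/a$ are locally bounded. For $J\subset\R$ with $\int_Ja^{-2}<\infty$, define the covariance
\[
K_J^a(O,O'):=\kappa^2\int_JR_{a(\tau)}(O_\tau-O'_\tau)\,d\tau.
\]
It is the uniform limit of $K^a_{J\cap[-l,l]}$. By Lemma~\ref{lem:entropy}(b), estimates that are uniform over bounded $J$ therefore extend to unbounded $J$.

A Brownian motion can be written as $B_s=x+\sqrt s\,O_{\log s}$. Hence, by \eqref{eq:scaling},
\begin{equation}\label{eq:motion}
Z_{r,t}(x)\ \text{ has covariance }\ K^a_{[\log r,\log t]},\qquad a(\tau)=\eps e^{-\tau/2}.
\end{equation}
A Brownian bridge on $[0,T]$ is an affine function of $s$ plus $\lambda_sO_\tau$, where $\lambda_s^2=s(T-s)/T$ and $\tau=\log(s/(T-s))$. The affine part cancels in the difference of two bridges, and $ds=\lambda_s^2\,d\tau$. So for all $x,y$,
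\begin{equation}\label{eq:bridge}
\cZ_{0,T}(x,y)/p_T(y-x)\ \text{ has covariance }\ K^a_\R,\qquad a(\tau)=2\eps T^{-1/2}\cosh(\tau/2).
\end{equation}
That both reduce to one stationary model is a form of the conformal invariance of the inverse-square potential \cite{AFF}. The next lemma lets us change the scale function and the mollifier.

\begin{lemma}\label{lem:compare}
Let $K$ and $\widetilde K$ be defined from mollifiers $\phi$ and $\widetilde\phi$. Fix bounded sets $I,J$ and a scale function $a$. There is $C$ such that, for every scale function $b$,
\[
\sD(K^a_I\,|\,K^a_J)\leq\sD(\widetilde K^b_I\,|\,\widetilde K^b_J)+C\sup_{I\cup J}b.
\]
\end{lemma}

\begin{proof}
For numbers $a,b>0$, put $S:=R_a*\widetilde\phi_b*\widetilde\phi_b=\widetilde R_b*\phi_a*\phi_a$. Then $\sup|S-R_a|\leq2b\sup|\nabla R_a|\leq Cb/a^3$. Also $\widetilde R_b-S$ is positive definite, because the Fourier transform of $\phi_a*\phi_a$ takes values in $[0,1]$. Replace $R_a$ by $S$ using Lemma~\ref{lem:entropy}(b), and then $S$ by $\widetilde R_b$ using Lemma~\ref{lem:entropy}(a).
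\end{proof}

\subsection{Entropy bounds and negative moments}
The free energy enters through the following lemma, which is proved in Appendix~\ref{app:bridge}.

\begin{lemma}\label{lem:bridge}
Let $\eps=1$ and $\bar Z_T:=\cZ_{0,T}(0,0)/p_T(0)$. If $\mathfrak f(\kappa)=0$, then $\E[\bar Z_T\log\bar Z_T]\leq4d\log T+C$ for all $T\geq2$.
\end{lemma}

\begin{proposition}\label{prop:entropy}
Suppose that $\mathfrak f(\kappa)=0$ for one mollifier. Then, for every mollifier, every scale function $a$ and every bounded interval $J$, we have $\sH(K^a_J)\leq4d|J|$.
\end{proposition}

\begin{proof}
Define $\widetilde K$ from the mollifier for which $\mathfrak f(\kappa)=0$, and let $b(\tau):=2T^{-1/2}\cosh(\tau/2)$. On the interval $\{|\tau|\leq\frac12\log T\}$ we have $b\leq2T^{-1/4}$, and this interval contains $n:=\lfloor\log T/|J|\rfloor$ non-overlapping translates $J_i$ of $J$. By Lemma~\ref{lem:bridge}, \eqref{eq:bridge} and superadditivity,
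\[
4d\log T+C\geq\sH(\widetilde K^b_\R)\geq\sum_{i=1}^n\sH(\widetilde K^b_{J_i})\geq n\big(\sH(K^a_J)-CT^{-1/4}\big).
\]
The last step uses stationarity and Lemma~\ref{lem:compare} with an empty conditioning set. Divide by $n$ and let $T\to\infty$.
\end{proof}

\begin{corollary}\label{cor:kc}
We have $\{\mathfrak f=0\}=[0,\kappa_c]$, where $\kappa_c$ does not depend on $\phi$, and $(d-2)/2\leq\kappa_c\leq4d$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:entropy}(a,b), $\mathfrak f$ is nonincreasing and continuous. Suppose that $\mathfrak f(\kappa)=0$ for one mollifier. For any other one, \eqref{eq:motion}, Proposition~\ref{prop:entropy} and Lemma~\ref{lem:entropy}(b,c) give $\E\log Z_T^1(0)\geq-4d\log T-C$, so its free energy vanishes too. Also, letting a constant $a$ tend to zero in $\frac12\rE^{\otimes2}[K^a_{[0,1]}]\leq4d$ gives $\kappa^2/(4(d-2))\leq4d$.

For the lower bound we use second moments, as in \cite[Section~2]{CRW}. By the Feynman--Kac formula, the exponential growth rate of $\E[Z^1_T(0)^2]$ is the supremum of $\kappa^2\int R_1f^2-\int|\nabla f|^2$ over $f$ with $\int f^2=1$. The function $R_1$ is an average of translates of $|x|^{-2}$. By Hardy's inequality, the rate is thus at most $0$ when $\kappa\leq(d-2)/2$. Since $-\E\log Z\leq\E[Z\log Z]\leq\log\E[Z^2]$ for $Z=Z^1_T(0)$, we get $\mathfrak f(\kappa)=0$.
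\end{proof}

From now on, and except in Appendix~\ref{app:bridge}, we assume \eqref{eq:assumption}.

\begin{lemma}\label{lem:negative}
Fix $q\in(0,1)$. If $0<r\leq t$, $0\leq F\leq1$ and $\rE_xF\geq q$, then
\begin{equation}\label{eq:negative}
\E\big[Z_{r,t}(x;F)^{-1}\big]\leq C(t/r)^C,\qquad\|\log Z_{r,t}(x;F)\|_4\leq C\big(1+\log(t/r)\big).
\end{equation}
If $r=0$, $t=1$ and $\eps\geq1/2$, both left sides are at most $C$.
\end{lemma}

\begin{proof}
Let $Z:=Z_{r,t}(x)$. Then $\E[Z\log Z]\leq4d\log(t/r)$ by \eqref{eq:motion} and Proposition~\ref{prop:entropy}. In the last case of the lemma, $\E[Z\log Z]\leq C$ by Lemma~\ref{lem:entropy}(b). The variable $W:=Z_{r,t}(x;F)/\rE_xF$ is a partition function for the path law reweighted by $F$, and $W\leq Z/q$. Hence
\[
\E[W\log W]\leq q^{-1}\big(\E[Z\log Z]+1+\log(1/q)\big),
\]
and Lemma~\ref{lem:entropy}(c) gives the first bound. The second follows from $\Pbb(|\log W|>u)\leq(1+\E[W^{-1}])e^{-u}$.
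\end{proof}

The next lemma is a case of Shamov's approximation theorem for multiplicative chaos \cite{Shamov}. We include a direct proof.

\begin{lemma}\label{lem:cutoff}
If $0<r\leq t$, $0\leq F\leq1$ and $\rE_xF>0$, then $\log Z^\eps_{r,t}(x;F)$ converges in $L^2$ as $\eps\to0$, and the limit does not depend on $\phi$.
\end{lemma}

\begin{proof}
Write $Z^\eps:=Z^\eps_{r,t}(x;F)$. For $g\in C_c^\infty(\R\times\R^d)$, put $\mathcal E(g):=e^{i\xi(g)+\|g\|^2/2}$ and
\[
\mathcal L(g):=\rE_x\Big[F\exp\Big(i\kappa\int_r^t\big(g(s,\cdot)*|\cdot|^{-2}\big)(B_s)\,ds\Big)\Big].
\]
Then $\E[Z^\eps\mathcal E(g)]=\mathcal L(\phi_\eps*g)$. By Proposition~\ref{prop:entropy} the $Z^\eps$ are uniformly integrable, so they have a weak limit point $Z$ in $L^1$ as $\eps\to0$. It satisfies $\E[Z\mathcal E(g)]=\mathcal L(g)$ for all $g$. This determines $Z$ and does not involve $\phi$.

Let $\Pi_\eps$ be the second quantization of the self-adjoint contraction $g\mapsto\phi_\eps*g$. It is a self-adjoint Markov operator with $\Pi_\eps\mathcal E(g)=\mathcal E(\phi_\eps*g)$, see \cite[Chapter~4]{Janson}. Testing against $\mathcal E(g)$ shows that $Z^\eps=\Pi_\eps Z$. The $\Pi_\eps$ are contractions of $L^1$ that converge to the identity on the span of the $\mathcal E(g)$, which is dense. Thus $Z^\eps\to Z$ in $L^1$. By \eqref{eq:negative}, $Z>0$ and the logarithms converge in $L^2$.
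\end{proof}

\subsection{Erasing the noise on an interval}
The quantity below is an analogue of the erasure entropy of \cite{VW}. It measures the effect of the noise on $I$ when the noise on both sides of $I$ is present.

\begin{proposition}\label{prop:erasure}
For every bounded interval $I$ there is $C$ such that $\sD(K^a_I\,|\,K^a_{J\setminus I})\leq C$ for all scale functions $a$ and all intervals $J\supset I$ with $\int_Ja^{-2}<\infty$.
\end{proposition}

\begin{proof}
We treat $\kappa<\kappa_c$ here, and the remaining case in Appendix~\ref{app:critical}. Choose an integer $m$ with $(1+1/m)\kappa^2\leq\kappa_c^2$. We prove the bound with $C=4dm|I|$. We may assume that $J$ is bounded and, by Lemma~\ref{lem:compare}, that $a$ is constant. We drop $a$ from the notation. Adding $K_I$ in $m$ equal steps and using Lemma~\ref{lem:entropy}(a),
\begin{equation}\label{eq:steps}
\sD(K_I\,|\,K_{J\setminus I})=\sum_{i=0}^{m-1}\sD\big(\tfrac1mK_I\,\big|\,K_{J\setminus I}+\tfrac imK_I\big)\leq m\,\sD\big(\tfrac1mK_I\,\big|\,K_J\big).
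\end{equation}
Let $I_i:=I+i|I|$ and $J^*:=\bigcup_{i=1}^n(J+i|I|)$. By stationarity, Lemma~\ref{lem:entropy}(a) and telescoping,
\[
n\,\sD\big(\tfrac1mK_I\,\big|\,K_J\big)\leq\sum_{i=1}^n\sD\Big(\tfrac1mK_{I_i}\,\Big|\,K_{J^*}+\tfrac1m\sum_{l=1}^{i-1}K_{I_l}\Big)\leq\sH\big((1+\tfrac1m)K_{J^*}\big).
\]
Proposition~\ref{prop:entropy}, at coupling $\kappa\sqrt{1+1/m}$, bounds the right side by $4d(n|I|+|J|)$. Divide by $n$, let $n\to\infty$ and substitute in \eqref{eq:steps}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

\subsection{Convergence of ratios}
The main estimate of the paper is the following. Its proof occupies Section~\ref{sec:swap}.

\begin{proposition}\label{prop:swap}
For each $q\in(0,1)$ there are $C,\alpha>0$ with the following property. Let $\eps>0$ and
\[
0<r\leq1/7,\qquad r_1,r_2\in[0,r],\qquad|x_1-x_2|\leq\sqrt r,\qquad t_1,t_2\in[1,1/r].
\]
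Let $F_1,F_2$ be functionals of $(B_s)_{s\geq1}$ with values in $[0,1]$, such that $\rE_{x_i}F_j\geq q$ for all $i,j$. Then
\begin{equation}\label{eq:swap}
\|X_{r_1}(x_1)-X_{r_2}(x_2)\|_2\leq Cr^\alpha,\qquad\text{where }\ X_u(x):=\log\frac{Z_{u,t_1}(x;F_1)}{Z_{u,t_2}(x;F_2)}.
\end{equation}
\end{proposition}

\begin{corollary}\label{cor:ratio}
Let $s>0$, $M\geq1$ and $t_1,t_2\in[s,Ms]$. Let $F_1,F_2$ be functionals of $(B_u)_{u\geq s}$ with values in $[0,1]$ and $\rE_xF_j\geq q>0$. Then $\log(Z^\eps_{t_1}(x;F_1)/Z^\eps_{t_2}(x;F_2))$ is bounded in $L^2$ by a constant $C(q,M)$. It converges in $L^2$ as $\eps\to0$, and the limit does not depend on $\phi$.
\end{corollary}

\begin{proof}
By scaling we take $s=1$, so that the variable is $X_0(x)$. For $r\leq1/(7M)$ we have $\|X_0(x)-X_r(x)\|_2\leq Cr^\alpha$, uniformly in $\eps$. For fixed $r$, the variable $X_r(x)$ has all the stated properties by Lemmas~\ref{lem:negative} and~\ref{lem:cutoff}. Take $r=1/(7M)$ for the bound, and let $r\to0$ for the other claims.
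\end{proof}

\subsection{Spatial decorrelation}
\begin{lemma}\label{lem:cov}
Let $Y(x):=\log(Z_1(x)/Z_{1/4}(x))$ with $\eps\leq1$, or $Y(x):=\log Z_1(x)$ with $\eps\in[1/2,1]$. Then $|\Cov(Y(x),Y(y))|\leq C(1+|x-y|)^{-1}$.
\end{lemma}

\begin{proof}
By Corollary~\ref{cor:ratio} and Lemma~\ref{lem:negative}, $\|Y(x)\|_2\leq C$. We may thus assume that $\ell:=|x-y|^{1/2}\geq10$.

\emph{Step 1: localization.} In the first case, erase the noise on $[0,r]$, where $r:=\ell^{-2/\alpha}/28$. By Proposition~\ref{prop:swap} and scaling, this changes $Y(x)$ by at most $C\ell^{-2}$ in $L^2$. In the second case, put $r:=0$. Now insert $F:=\1\{\sup_{s\leq1}|B_s-x|\leq\ell\}$ in each partition function. For $t\in\{1/4,1\}$ in the first case and $t=1$ in the second, the inequality $\log^2(1+u)\leq C\sqrt u$, the Cauchy--Schwarz inequality and Lemma~\ref{lem:negative} give
\[
\E\Big[\log^2\frac{Z_{r,t}(x)}{Z_{r,t}(x;F)}\Big]\leq C\Big(\rP_x(F=0)\,\E\big[Z_{r,t}(x;F)^{-1}\big]\Big)^{1/2}\leq C\ell^Ce^{-c\ell^2}.
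\]
So $Y(x)$ is within $C\ell^{-2}$ in $L^2$ of a function of the variables $\xi(g)$, where $g$ is supported within spatial distance $2\ell$ of $x$. The same holds for $y$.

\emph{Step 2: correlation of the two regions.} The maximal correlation between the $\sigma$-fields generated by two subspaces of a Gaussian space equals the maximal correlation between elements of these subspaces, see \cite{KR} or \cite[Chapter~10]{Janson}. It therefore suffices to prove that
\begin{equation}\label{eq:angle}
|\Cov(\xi(g),\xi(g'))|\leq C\ell^{-2}\|g\|\,\|g'\|
\end{equation}
for $g$ and $g'$ supported in the two regions. After scaling, the spatial supports lie in unit balls whose centers are at distance $\ell/2$. Multiply $|v-w|^{-2}$ by smooth cutoffs in $v$ and $w$, equal to $1$ on these balls and supported in the concentric balls of radius $2$. The product and its derivatives are $O(\ell^{-2})$, so its Fourier transform is at most $C\ell^{-2}(1+|\zeta|)^{-2d}(1+|\zeta'|)^{-2d}$. Since $\|g\|^2=c\iint|\hat g(s,\zeta)|^2|\zeta|^{2-d}d\zeta\,ds$, Parseval's identity and the Cauchy--Schwarz inequality yield \eqref{eq:angle}.
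\end{proof}

\subsection{Summation over scales}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $\eps\leq1$, let $N$ be the integer with $2^N\eps\in(1/2,1]$. Define
\begin{equation}\label{eq:Yj}
Y_j(x):=\log\frac{Z_{4^{-j}}(x)}{Z_{4^{-j-1}}(x)}\quad(0\leq j<N),\qquad Y_N(x):=\log Z_{4^{-N}}(x),
\end{equation}
and $Y_j:=0$ for $j>N$. By \eqref{eq:FK},
\begin{equation}\label{eq:decomposition}
h_\eps(t,x)-m_\eps=\log\frac{Z_t(x;e^{h_0(B_t)})}{Z_1(x)}+\sum_{j\geq0}\big(Y_j(x)-\E Y_j(x)\big).
\end{equation}
By Corollary~\ref{cor:ratio}, each term on the right is bounded in $L^2$ uniformly in $x$, and converges in $L^2$ for each $x$. By dominated convergence it is Cauchy in $L^2(\Pbb;L^2_{\rm loc})$. Its limit does not depend on $\phi$.

It remains to bound the tail of the series uniformly in $\eps$. By scaling and Lemma~\ref{lem:cov},
\begin{equation}\label{eq:covj}
|\Cov(Y_j(x),Y_j(y))|\leq C(1+2^j|x-y|)^{-1}.
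\end{equation}
We may assume $\sigma\leq1$. The kernel $k_\sigma$ of $(1-\Delta)^{-\sigma}$ is positive, is at most $C|z|^{2\sigma-d}$, and decays exponentially. Hence
\[
\E\big\|\chi\cdot(Y_j-\E Y_j)\big\|^2_{H^{-\sigma}}\leq C\int k_\sigma(z)(2^j|z|)^{-\sigma}dz\leq C2^{-\sigma j}.
\]
The square roots are summable in $j$, so \eqref{eq:decomposition} converges as claimed.
\end{proof}

\section{Proof of Proposition~\ref{prop:swap}: swapping in disordered blocks}\label{sec:swap}

\subsection{An approximate factorization}
Define the mean-one variables
\[
U_s(x):=\int\cZ_{s,s+1}(x,w)\,dw,\qquad V_t(y):=\int\cZ_{t-1,t}(w,y)\,dw.
\]
They are independent if $t-s\geq2$, and we then set
\[
\Theta_{s,t}(x,y):=\frac{\cZ_{s,t}(x,y)}{U_s(x)V_t(y)},\qquad d\Pbb^{x,y}_{s,t}:=U_s(x)V_t(y)\,d\Pbb.
\]
The next lemma says that $U$ and $V$ carry all of the singularity of $\cZ$ as $\eps\to0$.

\begin{lemma}\label{lem:factor}
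Fix $L\geq1$. Under $\Pbb^{x,y}_{s,t}$, the variables $\Theta_{s,t}(x,y)$ are uniformly integrable and their reciprocals are tight, uniformly over $\eps>0$, $t-s\in\{3,6\}$ and $|x-y|\leq2L$.
\end{lemma}

\begin{proof}
Write $\Theta$ and $\E^{x,y}$ for short. Let $\mathcal F$ be generated by the noise on $[s,s+1]\cup[t-1,t]$. Conditional laws given $\mathcal F$ are the same under $\Pbb$ and $\Pbb^{x,y}_{s,t}$. With the probability densities $\mu:=\cZ_{s,s+1}(x,\cdot)/U_s(x)$ and $\nu:=\cZ_{t-1,t}(\cdot,y)/V_t(y)$,
\[
\Theta=\iint\mu(v)\cZ_{s+1,t-1}(v,w)\nu(w)\,dv\,dw,\qquad\bar\Theta:=\E[\Theta\,|\,\mathcal F]=\iint\mu(v)p_{t-s-2}(w-v)\nu(w)\,dv\,dw.
\]
Note that $\bar\Theta\leq1$. Given $\mathcal F$, the ratio $W:=\Theta/\bar\Theta$ is a partition function in the sense of Lemma~\ref{lem:entropy}. Let $H:=\E[W\log W\,|\,\mathcal F]\geq0$.

The bridge partition function is $U_s(x)V_t(y)\bar\Theta W/p_{t-s}(y-x)$, and erasing the noise on $[s+1,t-1]$ removes the factor $W$. With $a$ as in \eqref{eq:bridge} and $I:=\{|\tau|\leq\log(t-s-1)\}$, Proposition~\ref{prop:erasure} gives
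\begin{equation}\label{eq:condentropy}
\E^{x,y}[\bar\Theta H]=p_{t-s}(y-x)\,\sD(K^a_I\,|\,K^a_{\R\setminus I})\leq C.
\end{equation}
Since $\Theta\log_+\Theta\leq\bar\Theta(W\log W+1)$, uniform integrability follows.

Under $\Pbb^{x,y}_{s,t}$, the densities $\mu$ and $\nu$ are independent, with means $p_1(\cdot-x)$ and $p_1(\cdot-y)$. By Jensen's inequality,
\[
\E^{x,y}[-\log\bar\Theta]\leq C+\tfrac12\,\E^{x,y}\iint|v-w|^2\mu(v)\nu(w)\,dv\,dw=C+\tfrac12(|x-y|^2+2d).
\]
Thus $1/\bar\Theta$ is tight, and then so is $H$, by \eqref{eq:condentropy}. Lemma~\ref{lem:entropy}(c) gives $\E[W^{-1}\,|\,\mathcal F]\leq e^{2H}$. So $1/W$ is tight, and hence so is $1/\Theta$.
\end{proof}

\subsection{A minorant of rank one}
\begin{lemma}\label{lem:rankone}
For all $L\geq1$ and $\delta>0$ there is $c_0\in(0,1)$ such that the following holds for every $\eps>0$. There are random functions $\sa,\sfb\geq0$ on $\R^d$, depending only on the noise in $[0,6]$, such that $\cZ_{0,6}(x,y)\geq\sa(x)\sfb(y)$ on $\R^d\times\R^d$ and
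\begin{equation}\label{eq:rankone}
\E\Big[\cZ_{0,6}(x,y)\,\1\big\{\sa(x)\sfb(y)<c_0\cZ_{0,6}(x,y)\big\}\Big]\leq\delta\,p_6(y-x)\qquad\text{for }|x|,|y|\leq L.
\end{equation}
\end{lemma}

\begin{proof}
Let $\pi(dw):=\1\{|w|\leq1\}V_3(w)U_3(w)\,dw$, with total mass $|\pi|$. The Markov property at time $3$ gives
\begin{equation}\label{eq:CK}
\cZ_{0,6}(x,y)\geq U_0(x)V_6(y)\int\Theta_{0,3}(x,w)\Theta_{3,6}(w,y)\,\pi(dw).
\end{equation}
For $\eta,\theta\in(0,1)$, define the random sets
\[
\mathcal G:=\{x:\pi(\Theta_{0,3}(x,\cdot)<\theta)\leq\eta\},\qquad\mathcal G':=\{y:\pi(\Theta_{3,6}(\cdot,y)<\theta)\leq\eta\}.
\]
If $|\pi|\geq3\eta$, $x\in\mathcal G$ and $y\in\mathcal G'$, the integral in \eqref{eq:CK} is at least $\eta\theta^2$. The lower bound on $\cZ_{0,6}$ therefore holds with
\[
\sa(x):=\eta\theta^2U_0(x)\1\{x\in\mathcal G,\ |\pi|\geq3\eta\},\qquad\sfb(y):=V_6(y)\1\{y\in\mathcal G'\}.
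\]

Put $c_0:=\eta^2\theta^2$. The event in \eqref{eq:rankone} is contained in
\[
A:=\{|\pi|<3\eta\}\cup\{\Theta_{0,6}(x,y)>1/\eta\}\cup\{x\notin\mathcal G\}\cup\{y\notin\mathcal G'\}.
\]
We estimate these four events under $\Pbb^{x,y}_{0,6}$. The measure $\pi$ depends only on the noise in $[2,4]$, so its law is the same as under $\Pbb$. Since $p_2\leq1$, we have $|\pi|\geq Z_{2,4}(0;\1\{|B_3|\leq1\})$. By Lemma~\ref{lem:negative}, the first event has probability at most $C\eta$. The second has probability at most $\eta$, because $\Theta_{0,6}(x,y)$ has mean $p_6(y-x)\leq1$. For the third, we use Markov's inequality and integrate out the independent factors $U_3(w)$ and $V_6(y)$:
\[
\Pbb^{x,y}_{0,6}(x\notin\mathcal G)\leq\frac1\eta\int_{|w|\leq1}\Pbb^{x,w}_{0,3}\big(\Theta_{0,3}(x,w)<\theta\big)\,dw.
\]
For fixed $\eta$, this tends to $0$ uniformly as $\theta\to0$, by Lemma~\ref{lem:factor}. The fourth event is treated in the same way.

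Choosing first $\eta$ and then $\theta$, we can make $\Pbb^{x,y}_{0,6}(A)$ as small as we wish, uniformly in $\eps$ and $|x|,|y|\leq L$. The left side of \eqref{eq:rankone} is at most $\E^{x,y}_{0,6}[\Theta_{0,6}(x,y)\1_A]$, which is then small by uniform integrability. This suffices, since $p_6(y-x)$ is bounded below for $|x|,|y|\leq L$.
\end{proof}

\subsection{Paths with many bad blocks are negligible}
We return to the setting of Proposition~\ref{prop:swap}. Until the last paragraph of this section we assume that $r_1,r_2\in[r^2,r]$. We translate space so that $x_1=0$. Set
\[
n:=\lfloor\log_7(1/r)\rfloor\geq1,\qquad s_k:=7^{k-n}\quad(0\leq k\leq n),\qquad\cZ_k:=\cZ_{s_{k-1},s_k}\quad(1\leq k\leq n).
\]
Thus $r\leq s_0$ and $s_n=1$. By the Markov property,
\begin{equation}\label{eq:skeleton}
Z^{ij}:=Z_{r_i,t_j}(x_i;F_j)=\int g_i(z_0)\prod_{k=1}^n\cZ_k(z_{k-1},z_k)\,f_j(z_n)\,dz_0\cdots dz_n,
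\end{equation}
where $g_i(z)\,dz:=\rE_{x_i}[e_{r_i,s_0};B_{s_0}\in dz]$ and $f_j(z):=\rE[e_{1,t_j}F_j\,|\,B_1=z]$. The factors in \eqref{eq:skeleton} are independent, and $\E f_j\leq1$. Let $Q^{ij}$ be the law on sequences $z=(z_0,\dots,z_n)$ whose density is the integrand divided by $Z^{ij}$. Since $t_j/r_i\leq r^{-3}\leq7^{6n}$, Lemma~\ref{lem:negative} gives a constant $C_1=C_1(q)$ such that
\begin{equation}\label{eq:apriori}
\E[1/Z^{ij}]\leq e^{C_1n},\qquad\|\log Z^{ij}\|_4\leq C_1n.
\end{equation}

Fix $L\geq8$ and $\delta\in(0,1)$. The $k$th block has length $6s_{k-1}$. After scaling, Lemma~\ref{lem:rankone} provides $\sa_k,\sfb_k$, depending only on the noise in this block, with $\cZ_k\geq\sa_k\otimes\sfb_k$. Given a sequence $z$, call the block $k$ \emph{diffusive} if $|z_{k-1}|,|z_k|\leq L\sqrt{s_{k-1}}$. Call it \emph{good} if
\[
\sa_k(z_{k-1})\sfb_k(z_k)\geq c_0\cZ_k(z_{k-1},z_k),
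\]
and \emph{bad} otherwise. Let $\mathcal B$ be the random set of sequences with more than $n/3$ bad blocks.

\begin{lemma}\label{lem:bad}
One can choose $L$ and $\delta$, depending only on $d$ and $C_1$, so that $\E Q^{ij}(\mathcal B)\leq e^{-n}$ for all $i,j$.
\end{lemma}

\begin{proof}
A sequence in $\mathcal B$ has at least $n/6$ blocks that are not diffusive, or at least $n/6$ blocks that are diffusive and bad. We bound the two contributions to $\E[Z^{ij}Q^{ij}(\mathcal B)]$.

If the block $k$ is not diffusive, then $|z_l-x_i|\geq(L/\sqrt7-1)\sqrt{s_l}\geq L\sqrt{s_l}/4$ for $l=k-1$ or $l=k$. The first contribution is therefore at most
\[
\rP_{x_i}\Big(\sum_{l=0}^n\frac{|B_{s_l}-x_i|^2}{s_l}\geq\frac{nL^2}{192}\Big).
\]
Each coordinate of the Gaussian sequence $(B_{s_l}-x_i)/\sqrt{s_l}$ has covariance matrix $(7^{-|l-l'|/2})$, whose norm is at most $3$. So one twelfth of the sum has an exponential moment of at most $2^{d(n+1)/2}$, and the probability is at most $2^{dn}e^{-nL^2/2304}$.

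For the second contribution, fix a set $S$ of blocks. By \eqref{eq:rankone} and independence, the sequences for which all blocks of $S$ are diffusive and bad contribute at most $\delta^{|S|}$. A union bound gives at most $2^n\delta^{n/6}$.

We can thus choose $L$ and $\delta$ so that $\E[Z^{ij}Q^{ij}(\mathcal B)]\leq e^{-(C_1+2)n}$. By \eqref{eq:apriori},
\[
\E Q^{ij}(\mathcal B)\leq\E\sqrt{Q^{ij}(\mathcal B)}\leq\E[Z^{ij}Q^{ij}(\mathcal B)]^{1/2}\,\E[1/Z^{ij}]^{1/2}\leq e^{-n}.\qedhere
\]
\end{proof}

\subsection{Swapping in good blocks}
The identity \eqref{eq:identity} below is the version of the swapping lemma of \cite[Appendix~C]{CNZ} that we need.

\begin{lemma}\label{lem:swapping}
Almost surely,
\[
\frac{|Z^{11}Z^{22}-Z^{21}Z^{12}|}{Z^{11}Z^{22}+Z^{21}Z^{12}}\leq(1-c_0^2)^{n/3}+\sum_{i,j}Q^{ij}(\mathcal B).
\]
\end{lemma}

\begin{proof}
Define kernels from pairs $(v,v')$ to pairs $(w,w')$ by
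\[
T_k:=\cZ_k(v,w)\cZ_k(v',w'),\qquad S_k:=\sa_k(v)\sfb_k(w)\,\sa_k(v')\sfb_k(w'),\qquad\Gamma_k:=T_k-S_k,
\]
and put $\omega:=g_1\otimes g_2-g_2\otimes g_1$. Then $Z^{11}Z^{22}-Z^{21}Z^{12}=\langle\omega T_1\cdots T_n,f_1\otimes f_2\rangle$. Since $0\leq S_k,\Gamma_k\leq T_k$, this integral remains absolutely convergent when any $T_k$ is replaced by $S_k$ or $\Gamma_k$.

Each $\Gamma_k$ is unchanged when both pairs are swapped. Hence $\omega\Gamma_1\cdots\Gamma_{k-1}$ is antisymmetric, like $\omega$. The kernel $S_k$ is unchanged when only $v$ and $v'$ are swapped, so it annihilates antisymmetric functions. Replacing $T_k$ by $\Gamma_k$ for $k=1,\dots,n$ in turn, we obtain
\begin{equation}\label{eq:identity}
Z^{11}Z^{22}-Z^{21}Z^{12}=\langle\omega\Gamma_1\cdots\Gamma_n,f_1\otimes f_2\rangle.
\end{equation}

The right side is an integral over two sequences $z,z'$. If a block is good for both, then $\Gamma_k\leq(1-c_0^2)T_k$ there. If $z,z'\notin\mathcal B$, at least $n/3$ blocks are good for both. Therefore
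\[
0\leq\langle(g_1\otimes g_2)\Gamma_1\cdots\Gamma_n,f_1\otimes f_2\rangle\leq Z^{11}Z^{22}\big((1-c_0^2)^{n/3}+Q^{11}(\mathcal B)+Q^{22}(\mathcal B)\big).
\]
The term with $g_2\otimes g_1$ obeys the same bound, with $21$ and $12$ in place of $11$ and $22$.
\end{proof}

\subsection{Conclusion of the proof of Proposition~\ref{prop:swap}}
Put
\[
\Lambda:=X_{r_1}(x_1)-X_{r_2}(x_2)=\log\frac{Z^{11}Z^{22}}{Z^{21}Z^{12}}.
\]
The left side in Lemma~\ref{lem:swapping} equals $\tanh(|\Lambda|/2)$. With Lemma~\ref{lem:bad}, this gives $\E[|\Lambda|\wedge1]\leq Ce^{-cn}$. By \eqref{eq:apriori},
\[
\E[\Lambda^2]\leq\E[|\Lambda|\wedge1]+\|\Lambda\|_4^2\,\Pbb(|\Lambda|>1)^{1/2}\leq Cn^2e^{-cn/2}.
\]
This proves \eqref{eq:swap} for $r_1,r_2\in[r^2,r]$.

It remains to show that $\|X_u(x_i)-X_r(x_i)\|_2\leq Cr^\alpha$ for $0\leq u<r^2$. Let $\rho_k:=r^{2^k}$. If $u\in[\rho_{l+1},\rho_l]$, we pass from $r$ to $u$ through $\rho_1,\dots,\rho_l$. At each step we apply the case already proved, with $\rho_k$ in place of $r$ and equal starting points. The total error is at most $C\sum_k\rho_k^\alpha\leq Cr^\alpha$. For fixed $\eps$ we have $X_u\to X_0$ in probability as $u\to0$, so the case $u=0$ follows from Fatou's lemma.\qed

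\section{Proofs of Theorems~\ref{thm:properties} and~\ref{thm:polymer}}\label{sec:properties}

\subsection{Estimates on the path and on the variance}
\begin{lemma}\label{lem:path}
There are $C,\alpha>0$ such that, for all $r\in(0,1/7]$ and all events $A$ depending only on $(B_s)_{r\leq s\leq1}$,
\[
\E\sQ_1^\eps(A)\leq Cr^\alpha+Cr^{-C}\rP_0(A)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $W:=Z_{r^2,1}(0;\1_A)/Z_{r^2,1}(0)$. Multiply times by $1/r$, and apply Proposition~\ref{prop:swap} with $t_1=t_2=1/r$, $F_1=(1+\1_A)/2$ and $F_2=1/2$. This gives $\|\log(1+\sQ_1^\eps(A))-\log(1+W)\|_2\leq Cr^\alpha$. Moreover $\E W\leq\E\sqrt W\leq Cr^{-C}\rP_0(A)^{1/2}$, by the Cauchy--Schwarz inequality and Lemma~\ref{lem:negative}.
\end{proof}

\begin{lemma}\label{lem:variance}
Let $\delta$ be sufficiently small. Suppose that $\psi=\phi_\delta$ and $\eps\leq\delta$, or that $\psi$ is the Dirac mass at $0$ and $\eps=\delta$. Then $\Var\int\log Z_1(x)\,\psi(dx)\asymp\log(1/\delta)$.
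\end{lemma}

\begin{proof}
Recall \eqref{eq:Yj}. For $j<k\leq N$, the field $Y_k$ depends only on the noise in $[0,4^{-k}]$. If $k\geq j+3$, Proposition~\ref{prop:swap} shows that $Y_j(x)$ is within $C4^{-\alpha(k-j)}$ in $L^2$ of a variable independent of this noise. Hence $|\Cov(Y_j(x),Y_k(y))|\leq C4^{-\alpha|k-j|}$ for all $j,k$, and the sum of the terms with $2^j\delta\leq1$ has variance at most $C\log(1/\delta)$. The other terms vanish in the Dirac case. For $\psi=\phi_\delta$, their standard deviations are at most $C(2^j\delta)^{-1/2}$ by \eqref{eq:covj}, and these have a bounded sum. This proves the upper bound.

For the lower bound we project on the first Wiener chaos. Let $q_s$ be the law of $B_s$ under $\E\sQ_1^\eps$. By Gaussian integration by parts and translation invariance, the projection is $\kappa\xi(g)$ with $g(s,\cdot)=\1_{[0,1]}(s)\,\phi_\eps*\psi*q_s$. For fixed $M\geq1$ and $r:=\delta^2$, the variance is thus at least
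\begin{equation}\label{eq:firstchaos}
\kappa^2\|g\|^2\geq c\int_r^1q_s\big(|x|^2\leq2Ms\big)^2\,\frac{ds}s.
\end{equation}
Let $A:=\{\int_r^1|B_s|^2s^{-2}ds>M\log(1/r)\}$. The integral equals $\int_{\log r}^0|O_\tau|^2d\tau$. On this interval, the covariance operator of a coordinate of $O$ has norm at most $4$ and trace $\log(1/r)$. So $\rE\exp(\frac1{16}\int|O_\tau|^2d\tau)\leq r^{-d/8}$, and $\rP_0(A)\leq r^{M/16-d/8}$. For $M$ large and $r$ small, Lemma~\ref{lem:path} gives $\E\sQ^\eps_1(A)\leq1/2$. Outside $A$, the times with $|B_s|^2\leq2Ms$ carry at least half of the measure $ds/s$ of $[r,1]$. Hence $\int_r^1q_s(|x|^2\leq2Ms)\,ds/s\geq\frac14\log(1/r)$. We conclude by \eqref{eq:firstchaos} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The limiting field}
\begin{proof}[Proof of Theorem~\ref{thm:properties}]
(i) By Corollary~\ref{cor:ratio}, $\E\log(Z_1^\eps(0)/Z^\eps_{1/4}(0))$ is bounded and converges as $\eps\to0$. Call the limit $-\gamma\log4$. By \eqref{eq:Yj}, scaling and Ces\`aro averaging, $m_\eps=-(\gamma\log4+o(1))N$, which is the stated asymptotics. For $\eps\leq1$, It\^o's formula gives
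\[
-\E\log\frac{Z_1(0)}{Z_{1/4}(0)}=\frac{\kappa^2}2\int_{1/4}^1\E\,(\sQ^\eps_s)^{\otimes2}\big[R_\eps(B_s-B_s')\big]ds\geq\frac{\kappa^2}{32}\int_{1/4}^1\E\big[\sQ_s^\eps(|B_s|\leq1)^2\big]ds.
\]
Since $\E\log\sQ^\eps_s(|B_s|\leq1)\geq-C$ by Corollary~\ref{cor:ratio}, Jensen's inequality shows that $\gamma>0$.

By the same corollary, $m_{\eps/\lambda}-m_\eps=\E\log(Z^\eps_{\lambda^2}(0)/Z^\eps_1(0))$ converges. Summing along a geometric sequence of values of $\eps$ identifies the limit as $-2\gamma\log\lambda$. The scaling relation follows, since for $h_0=0$ the fields $h_\eps(\lambda^2t,\lambda x)$ and $h_{\eps/\lambda}(t,x)$ have the same law.

(ii) Let $\eps\to0$ in Lemma~\ref{lem:variance}.

(iii) We raise the noise in a thin tube. Fix $\ell>0$ and let
\begin{equation}\label{eq:tube}
g(s,x):=\1_{[t/2,t]}(s)\,\ell^2\phi_\ell(x),\qquad\text{so that}\quad\|g\|^2=\tfrac t2R_1(0)\ell^2.
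\end{equation}
For $\beta>0$ let $d\Pbb_\beta:=e^{\beta\xi(g)-\beta^2\|g\|^2/2}d\Pbb$. Under $\Pbb_\beta$, the noise $\xi_\eps$ is shifted by a nonnegative function. For $\eps\leq\ell$, this function is at least $\beta/9$ on $[t/2,t]\times\{|x|\leq\ell\}$. Let $A:=\{|B_s|\leq\ell\text{ for }t/2\leq s\leq t\}$. By \eqref{eq:FK}, the $\Pbb_\beta$-law of $h_\eps(t,\psi)-m_\eps$ stochastically dominates the $\Pbb$-law of
\[
\frac{\kappa\beta t}{18}+\int\psi(x)\Big(\log Z_t\big(x;e^{h_0(B_t)}\1_A\big)-m_\eps\Big)dx.
\]
The integral does not involve $\beta$. By Corollary~\ref{cor:ratio} and Theorem~\ref{thm:main}, its $L^2$ norm is at most some $C_\ell$ for all small $\eps$. So the event $\{h_\eps(t,\psi)-m_\eps\geq\kappa\beta t/18-2C_\ell\}$ has $\Pbb_\beta$-probability at least $3/4$. Using the Cauchy--Schwarz inequality and then letting $\eps\to0$, we get
\[
\Pbb\big(h(t,\psi)\geq\kappa\beta t/18-2C_\ell\big)\geq\tfrac12e^{-\beta^2\|g\|^2}.
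\]
Hence $\liminf_{y\to\infty}y^{-2}\log\Pbb(h(t,\psi)\geq y)\geq-C\ell^2$, with $C$ independent of $\ell$. Let $\ell\to0$.

(iv) Let $\psi$ be supported in $\{|x|\leq\varrho\}$, and reverse time at $t$. Take two bounded initial data, imposed at times $t-S$ and $t-S'$, where $S\leq S'\leq4S$. By \eqref{eq:FK}, the difference $X(x)$ of the two solutions at $(t,x)$ is the logarithm of a ratio of partition functions. As $\int\psi=0$, Proposition~\ref{prop:swap} with $r=\varrho^2/S$ and scaling give
\[
\Big\|\int\psi(x)X(x)\,dx\Big\|_2\leq\int|\psi(x)|\,\|X(x)-X(0)\|_2\,dx\leq C\Big(\frac{\varrho^2}S\Big)^\alpha\int|\psi|
\]
for $S\geq7\varrho^2$. For smaller $S$, the same bound follows from Corollary~\ref{cor:ratio}. The bound passes to the limit $\eps\to0$ and is summable along $S=4^k$. Thus $h^\infty(t,\psi)$ exists and does not depend on $h_0$. The invariances follow by taking $h_0=0$ and using (i). For $h_0=0$ and $\psi=\phi_\delta-\phi$, summing over $k\geq0$ gives $\|h^\infty(1,\psi)-h(1,\psi)\|_2\leq C$ uniformly in $\delta\leq1$. The variance estimate now follows from (ii).
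\end{proof}

\subsection{The polymer}
\begin{proof}[Proof of Theorem~\ref{thm:polymer}]
By scaling, with $\eps=T^{-1/2}$, the variable $Z_T^1(0)$ is distributed as $Z_1^\eps(0)$, and the rescaled polymer measure as $\sQ^\eps_1$. The claims on the mean and the variance thus follow from Theorem~\ref{thm:properties}(i) and Lemma~\ref{lem:variance}.

Let $A_k$ be the event that $|B_s-B_{s'}|>7^{-k/4}$ for some $s,s'\in[7^{-k},1]$ with $|s-s'|\leq7^{1-k}$. Then $\rP_0(A_k)\leq C7^k\exp(-c7^{k/2})$, and Lemma~\ref{lem:path} gives $\E\sQ_1^\eps(A_k)\leq C7^{-\alpha k}$. The continuous paths from $0$ that avoid $A_k$ for all $k\geq k_0$ are equicontinuous. So the measures $\E\sQ_1^\eps$ are tight, and hence so are the laws of the random measures $\sQ_1^\eps$.

Let $F$ be bounded and Lipschitz on $C([0,1],\R^d)$, and put $F_s(B):=F(B_{\cdot\vee s})$. For $s>0$, Corollary~\ref{cor:ratio}, applied to an affine function of $F_s$, shows that $\sQ_1^\eps(F_s)$ converges in probability. By tightness, $\sup_\eps\E\sQ_1^\eps(|F-F_s|)\to0$ as $s\to0$. Hence $\sQ_1^\eps(F)$ converges in probability for every such $F$. Together with tightness, this shows that $\sQ_1^\eps$ converges in probability to a random probability measure $\sQ$.

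Suppose that $\sQ$ is deterministic. Take $t=\ell=\beta=1$ in \eqref{eq:tube}. Since $\Pbb_1$ is equivalent to $\Pbb$, we also have $\sQ^\eps_1\to\sQ$ under $\Pbb_1$. On the other hand, passing from $\Pbb$ to $\Pbb_1$ reweights $\sQ_1^\eps$ by $e^{\Xi_\eps}$, where $\Xi_\eps$ converges uniformly to the bounded continuous functional
\[
\Xi(B):=\kappa\int_{1/2}^1(\phi*|\cdot|^{-2})(B_s)\,ds.
\]
It follows that $\Xi$ is $\sQ$-almost surely equal to a constant $v$. But $F:=|\Xi-v|\wedge1$ is a continuous functional of $(B_s)_{s\geq1/2}$ with $\rE_0F>0$. By Corollary~\ref{cor:ratio}, $\log\sQ_1^\eps(F)$ is bounded in $L^2$, so $\sQ(F)>0$. This is a contradiction.
\end{proof}

\appendix
\section{Entropy of the bridge: Proof of Lemma~\ref{lem:bridge}}\label{app:bridge}
We adapt the fractional moment bound of Comets and Vargas \cite{CV}. Put $\eta:=T^{-2}$ and $\delta:=T^{-3}$. For $0\leq k\leq n$, let $z_k$ be the point of $\delta\mathbb Z^d$ nearest to $B_{kT}$, and let $P(z)$ be the law of $z=(z_k)$ under $\rP_0$. Let $\widehat B$ be obtained by adding to $B$ the piecewise linear interpolation of the values $z_k-B_{kT}$. Define $\widehat Z$ like $Z_{nT}(0)$, but with the noise evaluated along $\widehat B$. Since $|\widehat B-B|\leq\delta\sqrt d$ and $\nabla R_1$ is bounded, Lemma~\ref{lem:entropy}(b) gives
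\begin{equation}\label{eq:rounding}
\E\log Z_{nT}(0)\leq\E\log\widehat Z+C\delta nT.
\end{equation}

Given $z$, the path $\widehat B$ is a concatenation of independent Brownian bridges. So $\widehat Z$ is the $P$-average of a product of $n$ independent variables, each distributed as $\bar Z_T$ by \eqref{eq:bridge}. By Jensen's inequality and the subadditivity of $u\mapsto u^{1-\eta}$,
\begin{equation}\label{eq:fractional}
(1-\eta)\,\E\log\widehat Z\leq\log\sum_zP(z)^{1-\eta}+n\log\E\big[\bar Z_T^{1-\eta}\big].
\end{equation}
Given the past, the probability that $z_k-z_{k-1}=w$ is at most $C(\delta/\sqrt T)^de^{-|w|^2/(4T)}$. Hence $\sum_z\sqrt{P(z)}\leq(C\sqrt T/\delta)^{dn/2}$, and Jensen's inequality yields
\[
\sum_zP(z)^{1-\eta}\leq\Big(\sum_z\sqrt{P(z)}\Big)^{2\eta}\leq(C\sqrt T/\delta)^{\eta dn}.
\]
We combine this with \eqref{eq:rounding} and \eqref{eq:fractional}, divide by $n$ and let $n\to\infty$. As $\mathfrak f(\kappa)=0$,
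\begin{equation}\label{eq:fraclower}
-\log\E\big[\bar Z_T^{1-\eta}\big]\leq\eta d\log(C\sqrt T/\delta)+C\delta T.
\end{equation}

For $u>0$ and $\eta\leq1/2$, Taylor's formula in $\eta$ gives $u^{1-\eta}\leq u-\eta u\log u+C\eta^2(1+u\log_+^2u)$. The function $u\log_+^2u$ is convex. So its mean at $\bar Z_T$ is at most its mean at the log-normal weight of a single path, which is at most $CT^2$. Therefore
\[
\log\E\big[\bar Z_T^{1-\eta}\big]\leq-\eta\,\E[\bar Z_T\log\bar Z_T]+C\eta^2T^2.
\]
With \eqref{eq:fraclower}, this gives
\[
\E[\bar Z_T\log\bar Z_T]\leq d\log(C\sqrt T/\delta)+C\delta T/\eta+C\eta T^2\leq\tfrac72d\log T+C,
\]
as required.\qed

\section{The critical coupling in dimension three}\label{app:critical}
We prove Proposition~\ref{prop:erasure} for $d=3$ and $\kappa=\kappa_c$. Proposition~\ref{prop:entropy} holds for every mollifier, and by Lemma~\ref{lem:compare} we may work with a radial one.

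\emph{Step 1: conditioning on one side.} If $I$ and $J$ are disjoint adjacent intervals and $I$ is bounded, then
\begin{equation}\label{eq:onesided}
\sD(K^a_I\,|\,K^a_J)\leq4d|I|.
\end{equation}
As before, we may take $J$ bounded and $a$ constant. By time reversal we may take $J$ to the left of $I$. Put $I_i:=I+i|I|$. By stationarity, Lemma~\ref{lem:entropy}(a) and Proposition~\ref{prop:entropy},
\[
n\,\sD(K^a_I\,|\,K^a_J)\leq\sum_{i=0}^{n-1}\sD\big(K^a_{I_i}\,\big|\,K^a_{J\cup I_0\cup\dots\cup I_{i-1}}\big)\leq4d(|J|+n|I|).
\]
Letting $n\to\infty$ gives \eqref{eq:onesided}.

\emph{Step 2: the endpoint density.} Let $\mu:=\cZ_{0,1}(0,\cdot)/U_0(0)$, considered under the law $d\widetilde\Pbb:=U_0(0)\,d\Pbb$. Let $D$ be the difference of two conditionally independent samples from $\mu$. Apply \eqref{eq:onesided} with $J=(-\infty,0]$ and $I=(0,\log(1+\eta)]$, taking $a=\eps e^{-\tau/2}$ on $J$ and $a=be^{-\tau/2}$ on $I$ for a constant $b$. By \eqref{eq:motion}, the left side is the $\widetilde\Pbb$-mean of the entropy $\sH$ of a polymer of length $\eta$, started from $\mu$, with mollification scale $b$. Lemma~\ref{lem:entropy}(b) gives
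\[
\frac{\kappa^2}2\int_0^\eta\widetilde\E\big[(R_b*p_{2s})(D)\big]\,ds\leq4d\eta.
\]
Dividing by $\eta$, and letting $\eta\to0$ and then $b\to0$, we get $\widetilde\E|D|^{-2}\leq C$ by Fatou's lemma.

Put $f(\zeta):=\widetilde\E|\hat\mu(\zeta)|^2=\widetilde\E e^{i\zeta\cdot D}$. The law of $D$ is rotation invariant in $\R^3$, so
\[
0\leq f(\zeta)=\widetilde\E\,\frac{\sin(|\zeta||D|)}{|\zeta||D|}\leq\frac C{|\zeta|},\qquad\int\frac{f(\zeta)}{|\zeta|}\,d\zeta=c\,\widetilde\E|D|^{-2}\leq C.
\]
Consequently $\int f^2\leq C$, uniformly in $\eps$.

\emph{Step 3: joining two halves.} Under $\Pbb^{0,y}_{0,2}$, the variable $\Theta_{0,2}(0,y)$ is distributed as $(\mu*\mu')(y)$, where $\mu'$ is an independent copy of $\mu$. This uses the invariance of the noise under $(s,w)\mapsto(2-s,y-w)$. By Plancherel's identity,
\[
\int\E^{0,y}_{0,2}\big[\Theta_{0,2}(0,y)^2\big]\,dy=(2\pi)^{-3}\int f^2\leq C.
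\]
Pick $y$ with $|y|\leq1$ at which the integrand is at most $C$. Let $\bar Z:=\cZ_{0,2}(0,y)/p_2(y)$. Let $\bar Z_-$ and $\bar Z_+$ be its conditional expectations given the noise on $[0,1]$ and on $[1,2]$. By \eqref{eq:bridge}, these three variables have covariances $K^b_\R$, $K^b_{\R_-}$ and $K^b_{\R_+}$, where now $b(\tau):=\sqrt2\,\eps\cosh(\tau/2)$. By the nonnegativity of relative entropy and Jensen's inequality,
\begin{align*}
\sH(K^b_\R)-\sH(K^b_{\R_-})-\sH(K^b_{\R_+})&=\E\Big[\bar Z\log\frac{\bar Z}{\bar Z_-\bar Z_+}\Big]\leq\E\Big[\bar Z\log\frac{\bar Z}{U_0(0)V_2(y)}\Big]\\
&\leq\log\frac{\E^{0,y}_{0,2}[\Theta_{0,2}(0,y)^2]}{p_2(y)^2}\leq C.
\end{align*}

By stationarity it suffices to consider $I=[-l,l]$. Superadditivity and \eqref{eq:onesided} give
\[
\sH(K^b_{\R\setminus I})\geq\sH(K^b_{(-\infty,-l)})+\sH(K^b_{(l,\infty)})\geq\sH(K^b_{\R_-})+\sH(K^b_{\R_+})-8dl.
\]
Hence $\sD(K^b_I\,|\,K^b_{J\setminus I})\leq\sD(K^b_I\,|\,K^b_{\R\setminus I})\leq C+8dl$ for every bounded interval $J\supset I$. As $\eps\to0$, the function $b$ tends to zero uniformly on $J$. Lemma~\ref{lem:compare} then gives the same bound for every scale function and every mollifier.\qed

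\end{document}
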